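# Almost isometric models and an exponentially stable ending lamination theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The bi-Lipschitz model theorem describes the hyperbolic 3-manifold of a Kleinian surface group up to a fixed constant K. We show that a radius-R part of the model determines the hyperbolic metric up to a factor 1+Ce^{−cR}, and that an exponential rate is best possible. For closed surfaces we construct locally determined models with bi-Lipschitz constant 1+Ce^{−cr}, Margulis tubes included. We also show that doubly degenerate groups depend Hölder continuously on their ending laminations. No lower bound on the injectivity radius is assumed.

## 1. Introduction

Let S be a compact oriented surface with χ(S)<0. Let ρ be a Kleinian surface group for S, with quotient N_ρ and end invariants ν=(ν₋,ν₊).

### Previous results

Minsky [Mi] and Brock–Canary–Minsky [BCM] constructed a model M_ν and a K-bi-Lipschitz homeomorphism φ_ρ: M_ν→N_ρ, with K=K(S). They deduced the ending lamination theorem: ν determines N_ρ. Soma [So, Theorems 5.1 and 5.4] gave a geometric proof of both statements; see also Bowditch [Bow]. Later work gives models for geometric limits [OS] and for gluings with bounded combinatorics [BMNS], and effective length bounds [V]. These models also have a fixed bi-Lipschitz constant. Doubly degenerate groups are known to depend continuously on their laminations [LS], by an argument that gives no modulus of continuity.

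The known exponential estimates are the inflexibility theorems of McMullen [McM] and Brock–Bromberg [BB]. They say that a quasiconformal deformation of a whole manifold is exponentially close to an isometry deep in the convex core. McMullen assumes two-sided injectivity radius bounds. Brock and Bromberg remove these, and control the metric in the thick part and the complex lengths of short geodesics. Both need a global deformation, and none exists between distinct doubly degenerate groups.

### New results

Fix a small Margulis constant ε. A point is *thin* if it lies on an essential loop of length less than ε, and *thick* otherwise. A set is *saturated* if it contains each component of the thin part that it meets. In particular, every set of thick points is saturated.

A *δ-isometry on V* is a smooth map, defined on the 1-neighbourhood of V, whose lift to each unit ball of H³ centred over V is δ-close in C² to an orientation-preserving isometry. It is locally (1+O(δ))-bi-Lipschitz.

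We include in M_ν its tubes, its cusps, and its exterior E_ν=X×[0,∞), where X is the conformal boundary. A *match* is an orientation-preserving, locally isometric embedding ι: O→M_{ν′} of an open set O⊂M_ν. If O meets E_ν, we require that O∩E_ν=X₀×[0,∞) and that ι(p,t)=(ι₀(p),t)∈E_{ν′} there.

**Theorem 1 (local ending lamination theorem).** For every S there are c,C,R₀>0 with the following property. Let ρ,ρ′ be Kleinian surface groups and ι: O→M_{ν′} a match between their models. Let V⊂N_ρ be a saturated set whose R-neighbourhood lies in φ_ρ(O), where R≥R₀. Then on V the map φ_{ρ′}ιφ_ρ⁻¹ is homotopic, with tracks of length at most C, to an embedding that is a Ce^{−cR}-isometry.

The ending lamination theorem for surface groups is the limiting case O=M_ν, R→∞.

Now let S be closed. Let (v_i)_{i∈I} be the main tight geodesic of ν in the curve graph 𝒞(S). Fix a rule extending each multicurve v to a pants decomposition P(v). For a positive integer r put

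J={j∈ℤ : inf I ≤ (j−1)r and (j+1)r ≤ sup I}.

For j∈J∪(J+1), let Z_j be the maximal cusp with lower and upper parabolic loci P(v_{(j−4)r}) and P(v_{(j+4)r}). If (j−4)r≤inf I, give Z_j the lower end invariant ν₋ instead. If (j+4)r≥sup I, give it the upper end invariant ν₊.

**Theorem 2 (almost isometric model theorem).** For closed S there are c,C,r₀>0 with the following property. If r≥r₀ and J≠∅, there are product regions B_j⊂Z_j, and gluing maps from the top of B_j to the bottom of B_{j+1}, such that:

1. B_j and its gluing maps depend only on the v_i with |i−jr|≤5r, and on ν_± when this window reaches the corresponding end of I.
2. The glued piecewise hyperbolic manifold M_{ν,r} has a marking-preserving **(1+Ce^{−cr})-bi-Lipschitz** homeomorphism onto N_ρ.

Thus K can be replaced by 1+δ using windows of length O(log 1/δ). When both end invariants are filling laminations, I=ℤ and every piece is a compact part of a maximal cusp.

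**Corollary 3.** For closed S, the doubly degenerate group with ending laminations (λ₋,λ₊) is a locally Hölder function of (λ₋,λ₊). Here ∂𝒞(S) has a visual metric and the target is the character variety. Moreover, Ce^{−cR} in Theorem 1 cannot be replaced by any function ω(R) with ω(R)^{1/R}→0.

These results rest on a local inflexibility theorem. Let N,N′ be complete oriented hyperbolic 3-manifolds, U⊂N an open set, and f: U→N′ a map. Call y∈U *D-pinned* if one of the following holds.

- **(P1)** There are two loops at y, of length at most D, that do not commute in π₁(N,y).
- **(P2)** Some half-space of H³ within distance D of a lift of y projects into U, and the lift of f to it extends continuously to a conformal map of its open disc at infinity.

**Theorem 4 (local inflexibility).** Given K,D,ε, there are c,C,R₀>0 with the following property. Let f: U→N′ be an orientation-preserving, locally K-bi-Lipschitz embedding. Let V be saturated and R≥R₀. Suppose the R-neighbourhood of V lies in U and all its thick points are D-pinned. Then on V the map f is homotopic, with tracks of length at most C, to an embedding that is a Ce^{−cR}-isometry.

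No finiteness assumption is made on N. An upper bound on the injectivity radius suffices for pinning (§2).

We use the bi-Lipschitz model theorem as an input, and our constants are not explicit. Theorem 1 allows punctures and arbitrary end invariants. Theorem 2 and Corollary 3 are proved only for closed S.

**Method.** The map f has no boundary map, so we use an approximate one, F, and study the dyadic martingale of ∂̄F. At a pinned point, the value of the martingale is bounded by its later increments. This is a quantitative form of the line field arguments of Sullivan and McMullen [McM], in the spirit of Dorronsoro's quantitative differentiation [D]. The martingale must therefore grow exponentially in the number of thick scales. Its energy is bounded, so it starts exponentially small. Approximating by maximal cusps is an idea of Brock, Bromberg, Evans and Souto, described in [BB].

## 2. Preliminaries

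In §§2–4, constants depend only on K,D,ε, and R is large. We use the following standard facts.

**(F1)** Quasi-geodesics in H³ stay uniformly near geodesics (the Morse lemma). A path that is a uniform quasi-geodesic on every subinterval of a sufficiently large fixed length is a uniform quasi-geodesic [CDP, Chapter 3].

**(F2)** A locally K-bi-Lipschitz map B(p,R)→H³ is K-bi-Lipschitz on B(p,R/K²). Indeed, path lifting gives a K-Lipschitz inverse on the ball of radius R/K about the image of p.

**(F3)** Call an isometry *η-small at p* if it moves the sphere at infinity by at most η in the visual metric at p. For small η this means, up to constants, that its matrix is η-close to ±I in coordinates centred at p. It then moves points at distance d from p by O(ηe^d). If isometries g,g′ are within distance A on B(p,s), then g⁻¹g′ is O_A(e^{−s})-small at p, because each ray from p fellow-travels its image for time s.

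**(F4)** A (1+η)-quasiconformal homeomorphism of the sphere fixing 0,1,∞ is O(η)-close to the identity [AB].

**(F5)** If γ,γ′ generate a nonelementary discrete group, then |tr²γ−4|+|tr[γ,γ′]−2|≥1 [J].

Suppose y is thick and the injectivity radius is at most D₀ on the closed ball of radius T about y, with T=T(D₀,ε) large. Then y satisfies (P1) with D=2T+2D₀. Otherwise the elements moving a lift of y by at most D share an axis or a parabolic fixed point. Moving a distance T directly away from it makes all their displacements exceed 2D₀, which contradicts the injectivity radius bound.

Call f *(s,A)-straight at x* if B(x,s)⊂U and, for a lift p of x, a lift of f to B(p,s) is within distance A of an orientation-preserving isometry. We call that isometry a *witness* at p.

## 3. Straightness at thick points

**Proposition 5.** Let f: U→N′ be orientation-preserving and locally K-bi-Lipschitz. Suppose x is thick, B(x,R)⊂U, and every thick point of B(x,R) is D-pinned. Then f is (cR,C)-straight at x.

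### 3.1 The approximate boundary map

Let o be a lift of x. By (F2), after dividing R by K², the lift of f to B(o,R) is K-bi-Lipschitz. We call it f too. Put m=⌊R/10⌋ and τ=4^{−m}.

Let y₀ be a thick point within distance m of o. We choose it in §3.5, and no constant depends on the choice. Take upper half-space coordinates (z,t) with y₀=(0,1) and o=(0,σ), σ≤1. In the target, arrange that f(y₀)=(0,1) and that f(0,e^m) is vertically above it. Write

f=(Φ,H), Q₀=[−½,½]², 𝔅=Q₀×[τ,1], F(z)=Φ(z,τ).

The m-neighbourhood of the box 𝔅 lies in B(o,R).

The Gromov products at y₀ between points of 𝔅 and (0,e^m) are bounded. By the Morse lemma, so are the products at f(y₀) between points of f(𝔅) and ∞. Hence f(𝔅) lies in a fixed bounded Euclidean set.

For y=(z,t) and y′=(z′,t′), put ⟨y,y′⟩=|z−z′|+t+t′. In a bounded Euclidean set, the Gromov product at (0,1) is −log⟨y,y′⟩+O(1). It is also, up to O(1), the position along [y₀,y] of the centre of the triangle y₀yy′. By the Morse lemma, f coarsely preserves these centres and their order along the segment (compare [BS, §5]). So for y,y′,y″∈𝔅,

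⟨fy,fy′⟩/⟨fy,fy″⟩ ≤ C max(s^K,s^{1/K}), where s=⟨y,y′⟩/⟨y,y″⟩. (1)

The three points need not be distinct. Since ⟨y,y⟩=2t, it follows that if t′≤t and |z−z′|≤2t, then

|Φ(y′)−Φ(y)| ≤ CH(y) and H(y′) ≤ C(t′/t)^{1/K}H(y). (2)

For a dyadic square Q⊂Q₀ of level n≤2m, let ℓ_Q=2^{−n} be its side. Let y_Q be the point at height ℓ_Q over its centre, and put H_Q=H(y_Q). If P runs over the subsquares of Q of one fixed level at most 2m, then

Σ_P H_P² ≤ CH_Q² and ∫_Q|∇F|² ≤ CH_Q². (3)

To prove the first inequality, consider the discs with centre Φ(y_P) and radius H_P. By (2) they lie in one disc of radius CH_Q. Among those containing a given point, let P index the largest. Any other such P′ has ⟨fy_P,fy_{P′}⟩≤2⟨fy_P,fy_P⟩, so (1) gives ⟨y_P,y_{P′}⟩≤Cℓ_P. Thus the discs have bounded overlap, and we compare areas. The second inequality follows by taking level 2m, since |∇F(z)|≤CH(z,τ)/τ.

**Compactness.** Take a sequence of such data with m→∞, and squares Q of level less than m. Rescale by similarities so that Q becomes Q₀ and f(y_Q) becomes (0,1). A subsequence of the maps converges to an orientation-preserving bi-Lipschitz homeomorphism f_∞ of H³. Its boundary map F_∞ is an orientation-preserving homeomorphism. By (2), the rescaled maps satisfy |F(z)−Φ(z,t)|≤Ct^{1/K} for τ/ℓ_Q≤t≤1. So the rescaled maps F converge to F_∞ uniformly on Q₀.

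### 3.2 Thick scales

Call Q *marked* if its level is less than m and y_Q is within distance 1 of a thick point. In particular Q₀ is marked. Let k(Q) be the number of marked squares strictly containing Q.

**Lemma 6.** Let Q be marked, let T be a component of the thin part of H³, and let t≤ℓ_Q. Then {z∈Q : (z,t)∈T} is covered by two discs of radius C(tℓ_Q)^{1/2}.

*Proof.* Put y=y_Q and s=log(ℓ_Q/t). Let y′=(z,t)∈T, so d(y,y′)≥s.

If T is a horoball centred at ξ, its Busemann function gives (y′|ξ)_y≥(s−1)/2.

Otherwise T is the a-neighbourhood of a geodesic. Choose p on the geodesic with d(y′,p)<a. Since d(y,p)≥a−1, we get (y′|p)_y≥(s−1)/2. The point p is uniformly close to a ray from y to one of the two endpoints ξ of the geodesic. Hence (y′|ξ)_y≥s/2−C.

Two points associated with the same ξ have Gromov product at least s/2−C. Their horizontal distance is therefore at most Cℓ_Qe^{−s/2}. ∎

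**Lemma 7.** For each λ∈(0,1) there is c(λ)>0 such that

Σ_{level Q=m} λ^{k(Q)}H_Q² ≤ C2^{−c(λ)m}.

*Proof.* Let Q be marked. Consider the descendants P that are j levels below Q, have level at most m, and have no marked square strictly between P and Q. We claim that

Σ_P H_P² ≤ C₁2^{−j/K}H_Q². (4)

For j=1 this is (3). Let j≥2. The points attached to a square and to its child are less than 1 apart, and the unit ball about the point attached to each intermediate square is thin. So all the y_P lie in the thin component containing y_Q. By Lemma 6, the squares P lie in boundedly many squares Q′ that are ⌊j/2⌋ levels below Q. By (2), H_{Q′}²≤C2^{−j/K}H_Q². Now (3) gives (4).

Fix a set of k levels in {0,…,m−1}, including 0. Iterating (4), the level-m squares whose marked ancestors have exactly these levels satisfy ΣH_Q²≤C₁^k2^{−m/K}. Summing over all such sets gives, for small θ∈(0,λ),

Σθ^{k(Q)}H_Q² ≤ (1+θC₁)^m2^{−m/K} ≤ 2^{−m/(2K)}.

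Write λ=θ^b with 0<b<1, and apply Hölder's inequality together with ΣH_Q²≤C. ∎

### 3.3 The inequality at a marked square

Put w=∂̄F, and let w_Q be its mean on Q. Let Δ_Q be the function equal to w_{Q′}−w_Q on each child Q′ of Q, and to zero elsewhere. For dyadic squares of all levels, set

u_Q=|w_Q|²ℓ_Q², b_Q=‖Δ_Q‖₂², β_Q=Σ_{P⊆Q}(ℓ_P/ℓ_Q)b_P.

By orthogonality, Σb_Q<∞, and the sum of u_{Q′} over the children of Q is u_Q+b_Q.

On the interior of Q we can write

F = h + w_Q z̄ + E, with h holomorphic and ‖E‖_{L²(Q)} ≤ Cℓ_Qβ_Q^{1/2}. (5)

To see this, let Δ^j be the sum of the Δ_P over squares j levels below Q. For φ∈C_c^∞(ℂ), the Poincaré inequality and the identity ‖∇φ‖₂=2‖∂̄φ‖₂ give

|∫Δ^jφ| ≤ C2^{−j}ℓ_Q‖Δ^j‖₂‖∂̄φ‖₂.

By duality, Δ^j=∂̄E_j with ‖E_j‖₂≤C2^{−j}ℓ_Q‖Δ^j‖₂. Put E=Σ_{j≥0}E_j. Cauchy–Schwarz gives the bound in (5), and Weyl's lemma shows that h is holomorphic.

**Lemma 8.** Every marked Q satisfies u_Q ≤ C₂(β_Q+2^{−2m/K}H_Q²).

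*Proof.* **Step 1: pinned points.** Place a pinned point at (0,1). We claim there is Λ=Λ(D) such that one of the following holds.

- (a) Some deck transformation γ moves (0,1) by at most D and has lower left matrix entry of modulus at least 1/Λ. Moreover |z|,|γz|≤Λ for some z∈ℂ.
- (b) The disc at infinity in (P2) contains a Euclidean disc of radius 1/Λ lying in {|z|≤Λ}.

In case (P2), the disc has definite visual size, which gives (b).

In case (P1), the two elements γ₁,γ₂ have bounded entries. Suppose both lower left entries were very small. Then κ=[γ₁,γ₂] and both [κ,γ_i] would have trace near 2. By (F5), κ would generate an elementary group with each γ_i. The deck group is torsion-free and κ≠1, so γ₁ and γ₂ would commute, a contradiction. Take γ to be the γ_i with the larger lower left entry, and take z on its isometric circle. This gives (a).

**Step 2: a pinned point over the middle of Q.** Let ½Q be the concentric square of half the side. Fix t₀<1/(8Λ), small enough that two discs of radius Ct₀^{1/2}ℓ_Q cannot cover ½Q. By Lemma 6, the connected set ½Q×{t₀ℓ_Q} contains a thick point. This point is pinned. The points z and γz, or the disc, supplied by Step 1 lie in Q at distance at least ℓ_Q/8 from ∂Q.

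**Step 3: the estimate.** Suppose the lemma fails along a sequence, and rescale as in §3.1. By (5),

F_n=A_n+E_n, where A_n=h_n+q_n z̄ and |q_n|²=u_Q/H_Q².

Put η_n=‖E_n‖_{L²(Q₀)}+2^{−m_n/K}. Our assumption gives |q_n|/η_n→∞. By (3), q_n is bounded, so η_n→0 and m_n→∞. Pass to a subsequence on which q_n converges and F_n→F_∞. Then h_n converges in L², so A_n→F_∞ smoothly on compact subsets of the interior of Q₀. Let τ_n≤2^{−m_n} be the rescaled value of τ. By (2), the points f_n(z,τ_n) have Euclidean height O(η_n).

*Case (b).* After passing to a subsequence, a fixed closed disc Y in the interior of Q₀ lies well inside all the discs at infinity. Let a_n be the conformal boundary maps. By (F1) and (F2), vertical rays over Y, starting at a fixed small height, map to uniform quasi-geodesics. Hence f_n(z,τ_n) is uniformly near the ray from (0,1) to a_n(z). It follows that |F_n−a_n|≤Cη_n on Y. Thus

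‖h_n−a_n+q_n z̄‖_{L²(Y)} ≤ Cη_n.

Pair with ∂̄φ, where φ is a fixed bump function supported in Y with ∫φ=1. This gives |q_n|≤Cη_n, a contradiction.

*Case (a).* We have f_nγ_n=g_nf_n, where g_n is a deck transformation of the target. Both γ_n and g_n are bounded, so we may assume γ_n→γ and g_n→g. Then γ is not affine, and F_∞γ=gF_∞. By Step 2 there is a closed disc Y such that Y and γY lie in the interior of Q₀. So g has no pole on F_∞(Y). The g_n, acting on the closed half-space, are therefore uniformly Euclidean Lipschitz near that set.

For z∈Y, the point γ_n(z,τ_n) is at bounded hyperbolic distance from (γ_nz,τ_n). Their images under f_n are thus O(η_n) apart in the Euclidean metric. This gives |F_nγ_n−g_nF_n|≤Cη_n on Y, and hence

‖A_nγ_n−g_nA_n‖_{L²(Y)} ≤ Cη_n.

By the chain rule, ∂̄(A_nγ_n−g_nA_n)=q_nζ_n, where

ζ_n = conj(∂γ_n) − (∂g_n)∘A_n → ζ = conj(∂γ) − (∂g)∘F_∞

uniformly on Y. Since γ is not affine, conj(∂γ) has negative Jacobian. The map (∂g)∘F_∞ has nonnegative Jacobian. So ζ is not identically zero. Choose a test function φ supported in Y with ∫ζφ≠0. Pairing with ∂̄φ gives |q_n|=O(η_n), again a contradiction. ∎

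### 3.4 Summing over scales

Choose a∈(0,¼] with 3aC₂≤¼, and put W_Q=(1−a)^{k(Q)}. Summing over the children Q′ of Q gives

Σ_{Q′}W_{Q′}u_{Q′} ≥ W_Qu_Q + ¾W_Qb_Q − a·1_{Q marked}W_Qu_Q.

No square of level at least m is marked. So for n≥m, (3) and Lemma 7 give

Σ_{level n}W_Qu_Q ≤ Σ_{level m}W_Q∫_Q|w|² ≤ C2^{−cm}.

Telescoping over all levels, we obtain

u_{Q₀} + ¾Σ_QW_Qb_Q ≤ C2^{−cm} + aΣ_{Q marked}W_Qu_Q. (6)

If P is j levels below Q, then W_Q≤(4/3)^jW_P. Therefore

Σ_QW_Qβ_Q ≤ Σ_PW_Pb_P Σ_{j≥0}(2/3)^j = 3Σ_PW_Pb_P.

By Lemma 8 and (3), the last term of (6) is at most ¼ΣW_Pb_P+Cm2^{−2m/K}. Absorb the first part into the left side. Since W_P≥ℓ_P, we conclude that

u_{Q₀}+β_{Q₀} ≤ C2^{−cm}.

By (5), there is a holomorphic h with ‖F−h‖_{L²(Q₀)}≤C2^{−cm}.

### 3.5 End of the proof of Proposition 5

By (2), F is bounded and |F(z)−F(z′)|≤C(|z−z′|+τ)^{1/K}. Cauchy's estimates bound h′ and h″ on {|z|≤1/3}. Averaging over a disc of small radius ϱ gives, for |z|≤¼,

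|F(z)−h(z)| ≤ Cϱ⁻¹2^{−cm}+C(ϱ+τ)^{1/K}.

Taking ϱ=2^{−cm/2}, we get |F−h|≤C2^{−c₁m} there, for a uniform c₁∈(0,1).

Also |h′(0)| is bounded below for large m. Otherwise the compactness statement in §3.1 would give an injective holomorphic limit with a critical point.

Now choose y₀ so that σ=2^{−c₁m/2}. This is possible because every sphere about o contains a thick point. Indeed, a thin sphere would lie in one thin component, which is convex and so would contain o.

Let (z,t) be within distance ¼log(1/σ) of o. Then |z|,t≤σ^{3/4} and t≥σ^{5/4}. At both z and z+t, the map F differs from L(z)=h(0)+h′(0)z by O(σ^{3/2}), which is much smaller than t. So |F(z+t)−F(z)|≍t.

By (1), ⟨f(z,τ),f(z+t,τ)⟩≍H(z,t). By (2), the two heights in this expression are negligible compared with H(z,t), since τ/t is small. Hence H(z,t)≍t. Then (2) gives |Φ(z,t)−L(z)|≤Ct.

So on this ball f is within bounded distance of the isometry (z,t)↦(L(z),|h′(0)|t). The radius of the ball is at least cR. ∎

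## 4. Smoothing and the thin part

**Lemma 9.** Let f be a locally K-bi-Lipschitz embedding that is (s,A)-straight at every point of a set V, with s large in terms of K and A.

1. Over the 2-neighbourhood of V, each local lift of f determines a smooth PSL₂(ℂ)-valued function G, equivariantly under deck transformations. If g is a witness at a point p over V, then g⁻¹G is O(e^{−s})-close to the identity in C² on B(p,2), in coordinates centred at p.
2. The map y↦G(y)y descends to an O(e^{−s})-isometry ψ on V. It is an embedding, and is homotopic to f with tracks of length at most A+1.

*Proof.* Over the 3-neighbourhood of V, choose witnesses g_q of (s−4,A)-straightness measurably and equivariantly. To do so, partition this neighbourhood into small Borel sets and choose one witness over each. By (F3), witnesses at nearby points differ by O(e^{−s})-small isometries.

Let χ be a smooth radial bump function of radius 1 and integral 1. Define G(y) to be the matrix ∫χ(d(y,q))g_q dq, rescaled to determinant 1. The signs of the matrices are chosen so that g_y⁻¹g_q is near I. This construction commutes with left and right multiplication, so it is equivariant. Differentiating under the integral gives (1).

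Everything in (2) follows from (1) except injectivity. Suppose ψ(x)=ψ(x′). The two tracks join f(x) to f(x′) by a path of length at most 2A+2. Since f is an embedding, this pulls back to a path of bounded length from x to x′. Lift it to a path from p to p′. The lift of ψ takes the same value at p and p′, and at both points it is O(e^{−s})-close to the witness at p. So d(p,p′)=O(e^{−s}). The lift is injective on B(p,1), so p=p′. ∎

**Proposition 10.** Under the hypotheses of Theorem 4, f is (cR,C)-straight at every point of V.

Theorem 4 follows from this proposition and Lemma 9.

*Proof.* By Proposition 5, f is (s,A)-straight at the thick points of the closure of V, with s=cR. Let T⊂H³ be a thin component lying over V, and let p∈T. If d(p,∂T)≤s/2, use a witness at the nearest point of ∂T. We may therefore assume that T is a horoball or a tube of radius at least s/2.

Lift f to the R-neighbourhood of T, which is convex. Lemma 9 gives a smooth function G along ∂T whose derivative is O(e^{−s}). Let π be the nearest-point projection to the closure of T. Define a map of all of H³ by

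f̂(y)=f(y) for y∈T, and f̂(y)=G(π(y))y for y∉T.

We claim that f̂ is a uniform quasi-isometric embedding. Fix L, and consider a ball B of radius L.

- If B⊂T, then f̂ is K-bi-Lipschitz on B by (F2).
- If B meets ∂T, then for large s the map f̂ is within A+1 of one witness on B.
- Suppose B is outside T, at distance d from it. Then π(B) has intrinsic diameter O(Le^{−d}). The values of G on π(B) differ by O(Le^{−d−s})-small isometries. By (F3), f̂ is within O_L(e^{−s}) of one isometry on B.

Choose L by (F1), in terms of K and A, and then take R large. The claim follows.

So f̂ extends to a continuous injection F̂ of the sphere, which must be a homeomorphism. Let ξ be a point of the sphere other than the one or two ideal points of T. The normal ray from π(ξ) to ξ is mapped by the single isometry G(π(ξ)). Hence

F̂(ξ)=G(π(ξ))ξ.

The derivative of π at ξ is bounded in the visual metric at π(ξ). So the derivative of F̂ at ξ differs from that of the Möbius map G(π(ξ)) by a relative error O(e^{−s}). Points are removable, so F̂ is (1+O(e^{−s}))-quasiconformal on the whole sphere.

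By (F4), there is a Möbius map g such that g⁻¹F̂ is O(e^{−s})-close to the identity as seen from p. It is then O(e^{−s/2})-close to the identity as seen from any y∈B(p,s/2). Regard y as the centre of an ideal triangle. The Morse lemma shows that g⁻¹f̂(y) is at bounded distance from y. Since B(p,s/2)⊂T, the isometry g is a witness at p. ∎

## 5. Proof of Theorem 1

From now on constants depend only on S. We use the following statements from [Mi, §8], the Bilipschitz Model Theorem of [BCM], and [So, §§3–5].

**(M1)** The model M_ν is the union of blocks, boundary blocks, tubes and the exterior.

- Blocks have finitely many isometry types, and each contains a π₁-injective pair of pants.
- A tube is a hyperbolic tube or a rank-one cusp. Its boundary lies in the blocks and boundary blocks, and is foliated by loops of a fixed length that represent a simple curve of S.
- The exterior X×[0,∞) has metric e^{2t}g_X+dt². Here g_X is a complete conformal metric with injectivity radius bounded below.
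- Boundary blocks lie within bounded distance of the exterior.

**(M2)** The map φ_ρ: M_ν→N_ρ is a K-bi-Lipschitz homeomorphism preserving orientation and marking. It extends continuously to a conformal homeomorphism of the conformal boundaries. For ε=ε(S) small enough, which we assume, each thin component of N_ρ lies in the image of one tube.

Put f=φ_{ρ′}ιφ_ρ⁻¹ on U=φ_ρ(O). This is a locally K²-bi-Lipschitz embedding. By Theorem 4, it suffices to show that each thick point y within R/2 of V is D-pinned for a uniform D.

Points deep in a model tube lie on very short essential loops. So φ_ρ⁻¹(y) is within bounded distance of a block or of the exterior. Near a block, its pair of pants gives (P1).

Otherwise φ_ρ⁻¹(y) is near a point (p,t) of the exterior. Work in universal covers, and write φ for the lift of φ_ρ. Let Y be the g_X-disc of radius e^{−t} about p, and put Ω=Y×(t,∞). By the definition of a match, f is defined near the closure of φ(Ω) and is conformal at infinity there. It remains to find a half-space in φ(Ω) near y.

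Every point of the frontier of Ω is joined to (p,t), within the frontier, by a horizontal path of length at most 1 followed by a vertical segment. Vertical segments minimize distance, so these paths are uniform quasi-geodesics. Put y′=φ(p,t). By the Morse lemma, every geodesic from y′ to φ(Fr Ω) stays uniformly near φ(Fr Ω).

The point y″=φ(p,t+L) is at distance at least L/(2K) from φ(Fr Ω). Let ℋ be the half-space not containing y′ whose boundary is orthogonal to [y′,y″] at y″. Every geodesic from y′ to ℋ passes within 1 of y″. So for a large uniform L, the half-space ℋ misses φ(Fr Ω). It contains y″, so it lies in φ(Ω). This gives (P2) and proves Theorem 1. ∎

We have also shown that Proposition 10 applies to f. If ν=ν′ and O=M_ν, we may let R→∞. A limit of witnesses at a fixed point is then an isometry at bounded distance from the lift of f. It is therefore equivariant, which recovers the ending lamination theorem.

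## 6. Closed surfaces

### 6.1 Heights and locality

Let S be closed. We recall Soma's construction of the model in S×ℝ [So, §§2–3].

Start with the vertical annuli v_i×[i,i+1], extending the first and last, if they exist, to ∓∞. Their complement is divided into maximal product regions called bricks. In each brick whose top and bottom both carry curves or laminations, insert the annuli of a tight geodesic joining these data. Repeat; the process stops after at most 3·genus(S)−3 rounds. Finally, thicken the annuli to tubes and give the remaining bricks the standard block metrics. The metric on a tube is determined by its boundary and meridian. Boundary blocks and the exterior are attached at ±∞.

The model theorem holds uniformly for all choices of tight geodesics. We fix once and for all a choice in each proper subsurface for each pair of initial and terminal data.

Define the *height* ht to be the ℝ-coordinate, truncated to [inf I, sup I]. Transfer it to N_ρ by φ_ρ.

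We also use [BB, Theorem 7.16]. If simple curves α,α′ are represented in N_ρ by loops of length at most L based at x,x′, then

d_𝒞(α,α′) ≤ C_L d(x,x′)+C_L. (7)

**Lemma 11.**

1. The height varies by at most 3 on each thin component.
2. We have |ht x−ht x′|≤Cd(x,x′)+C. If a simple curve α is represented by a loop of length at most L at x, then d_𝒞(α,v_{⌊ht x⌋})≤C_L.
3. There is n₀=n₀(S) with the following property. If two main geodesics coincide on an index interval [a,b], then the two models have the same pieces, glued in the same way, at heights in [a+n₀,b−n₀]. If b is the last index of both and the upper end invariants agree, the agreement includes the whole upper end. The same holds for lower ends.

*Proof.* A curve crossing neither v_i nor v_j forces |i−j|≤2. So every annulus in the construction has height range at most 3. The same holds for every brick, since it has a vertical side on an annulus. With (M2), this proves (1).

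Each point x outside the exterior lies on a loop of bounded length representing a simple curve at bounded distance from v_{⌊ht x⌋}. In a block or boundary block, use the curve of an adjacent tube. In a tube, push a boundary loop radially inwards. On each exterior component the height is constant, and essential loops of bounded length stay near its boundary. So (2) follows from (7).

In each round, the annuli inserted at height t depend only on a brick and the data on its top and bottom. These are determined by the earlier annuli and end data at heights within 4 of t. The number of rounds is bounded, and each tube is determined by the pieces adjacent to it. This proves (3). ∎

The identification in (3) is a marking-preserving match. By (1), (2) and Theorem 1, it yields a Ce^{−cn}-isometry on the region whose heights are at least n away from all unmatched heights. This map changes heights by a bounded amount.

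We need two further facts.

**Truncation.** Cut a long tight geodesic at some index. Replace the new terminal simplex by one of its curves, and tighten at the adjacent index. Tightening at one index preserves tightness at its neighbours [MM2, proof of Lemma 4.5]. So the result is a tight geodesic that differs from the original segment in at most two simplices at the cut end.

**Realization.** A pair of end invariants sharing no parabolic curve and no ending lamination is realized by a Kleinian surface group [O]. For maximal cusps see also [KMS]. In particular, the Z_j exist.

### 6.2 Proof of Theorem 2

As the main geodesic of Z_j, use the truncation of (v_i) to I∩[(j−4)r,(j+4)r]. Fix the model map of Z_j in terms of the data defining Z_j and this geodesic. Lemma 11 gives partially defined, uniformly locally bi-Lipschitz embeddings

f_j: Z_j→N_ρ and k_j: Z_j→Z_{j+1},

with f_j=f_{j+1}k_j on their common domain.

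Apply Proposition 10 and Lemma 9 to the saturation of {(j−2)r≤ht≤(j+2)r}⊂Z_j. We obtain embeddings

ψ_j into N_ρ and χ_j into Z_{j+1}.

Both are Ce^{−cr}-isometries, and both change heights by at most C. We construct χ_j from k_j alone, without reference to ρ.

**The model.** For j∈J, let Σ_j⊂Z_j be a smooth approximation to the image of the level surface at height jr. Let B_j be the region of Z_j between χ_{j−1}(Σ_{j−1}) and Σ_j. If one of these surfaces is undefined, let B_j continue to the corresponding end.

For large r the two surfaces are disjoint. They are embedded homotopy equivalences in Z_j≅S×ℝ, so B_j is a product region. Glue B_j to B_{j+1} by χ_j. This defines M_{ν,r}≅S×ℝ with a complete path metric, and statement (1) holds by construction.

**The homeomorphism.** Near Σ_j, compose a witness for k_j with a witness for f_{j+1}. The result is a witness for f_j on a ball of radius cr, with a uniform constant. By (F3) and Lemma 9, corresponding lifts of ψ_j and ψ_{j+1}χ_j are therefore Ce^{−cr}-close in C¹ on the 2-neighbourhood of Σ_j. This holds at thin points too.

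Interpolate between these two maps along the short geodesics joining their lifts. Use a cutoff function with bounded gradient, supported in that neighbourhood and equal to 1 near Σ_j. The resulting maps on the B_j fit together to give a local homeomorphism

Ψ: M_{ν,r}→N_ρ

that is locally (1+Ce^{−cr})-bi-Lipschitz and preserves the marking.

The source is complete, so Ψ is a covering map. Take j∈J and a point of N_ρ of height (j−½)r. Since heights change by at most C, its preimages lie in B_j, away from the interpolation region. There Ψ=ψ_j, which is injective. So the covering has degree one. A homeomorphism of length spaces that is locally (1+Ce^{−cr})-bi-Lipschitz is globally so. ∎

### 6.3 Proof of Corollary 3

Nearby laminations give main geodesics that fellow-travel but need not coincide. The next proposition handles this.

**Proposition 12.** Suppose the main geodesics (v_i),(v′_i) of ρ,ρ′ are defined for |i|≤n, and d_𝒞(v_{±n},v′_{±n})≤b. For large n, there is a marking-preserving Ce^{−cn}-isometry from {|ht|≤n/2}⊂N_ρ into N_{ρ′} that changes heights by at most C. The constants depend only on S and b.

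*Proof.* For each sign, choose curves α₀^±,…,α_l^± with 1≤l≤b+2, such that α₀^±⊂v_{±n}, α_l^±⊂v′_{±n}, and consecutive curves are disjoint or equal. Let Γ_k be a tight geodesic from α_k^− to α_k^+, indexed starting at −n. Take Γ₀ and Γ_l to be truncations of the given main geodesics.

For 1≤k≤l, let Y_k be a maximal cusp whose parabolic loci contain α_{k−1}^±∪α_k^±. Both Γ_{k−1} and Γ_k can serve as its main geodesic. The two resulting height functions differ by a bounded amount. Indeed, by Lemma 11(2), if a simple curve α has a bounded loop at x, then both heights of x equal d_𝒞(α,α_k^−)−n up to a bounded error.

In the chain N_ρ,Y₁,…,Y_l,N_{ρ′}, consecutive manifolds have main geodesics that coincide on [−n+C,n−C]. So each maps to the next by a Ce^{−cn}-isometry on {|ht|≤3n/4}. Compose these maps, of which there are at most b+3. ∎

**Hölder continuity.** Fix a doubly degenerate group ρ₀ with filling ending laminations. Use the simplex of index 0 on its main geodesic as the base point of 𝒞(S). Choose based loops in N_{ρ₀} that generate π₁(S).

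For pairs of laminations in a small neighbourhood of those of ρ₀, index the main geodesics so that index 0 is near the base point. The graph 𝒞(S) is hyperbolic [MM1], so Proposition 12 applies with a uniform b. It carries the chosen loops to loops of bounded length and bounded height in each of the corresponding manifolds.

Suppose two pairs in this neighbourhood satisfy (λ_±|λ′_±)≥n. Apply Proposition 12 to them. Along the lifted loops, the resulting map is O(e^{−cn})-close to one isometry. So, after conjugation, the two representations are bounded on the generators and differ on them by O(e^{−cn}). A visual metric is comparable to e^{−a(λ|λ′)} for a fixed a>0. This is the Hölder estimate, with exponent c/a.

**Optimality.** Let Θ be a pseudo-Anosov class with repelling and attracting laminations λ₋,λ₊. Choose a third filling lamination λ. Let ρ_n have end invariants (λ₋,Θⁿλ), and let ρ_∞ have end invariants (λ₋,λ₊). Then ρ_n=Θⁿρ₀, Θ fixes ρ_∞, and ρ_n≠ρ_∞.

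The class Θ acts loxodromically on 𝒞(S) [MM1]. So the main geodesics of ρ_n and ρ_∞ fellow-travel on an index interval [−cn,cn]. In particular ρ_n→ρ_∞.

The character variety is smooth near ρ_∞, and Θ⁻¹ is Lipschitz there. Hence d(ρ_{n+1},ρ_∞)≥θ·d(ρ_n,ρ_∞) for some θ>0 and all large n. The convergence is thus at most exponentially fast. A superexponential bound in Theorem 1 would pass through the proof of Proposition 12 and give superexponential convergence, a contradiction. ∎
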